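\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathscr N}
\newcommand{\F}{\mathscr F}
\newcommand{\Hs}{\mathscr H}
\newcommand{\bu}{\mathbf u}
\newcommand{\divS}{\operatorname{div}_S}
\newcommand{\tn}[1]{{|\!|\!|}#1{|\!|\!|}}

\begin{document}
\title{Transonic accretion onto rotating and moving black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of steady transonic flows of a relativistic perfect fluid into a Kerr black hole, which may be moving through the fluid. We start from the explicit solution for a stiff fluid, the relativistic counterpart of incompressible flow, and continue it in the compressibility. This gives lightly compressible flows for every subextremal spin and every subluminal wind, together with an expansion of Janzen--Rayleigh type. The same continuation theorem yields flows for slowly rotating, slowly moving holes under the standard equations of state, and for a hole of any spin, including extremal, at rest in a cold polytropic gas.
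\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A black hole immersed in a gas draws the gas in. The basic model of this process, due to Hoyle, Lyttleton, and Bondi~\cite{HL,BH,Bondi}, is a steady flow that is uniform far from the hole. Bondi solved the spherically symmetric Newtonian problem, and Michel~\cite{Michel} its analogue for a Schwarzschild black hole; see~\cite{CS} for a rigorous treatment. These flows are transonic: they are subsonic at infinity and accelerate smoothly through the speed of sound.

Real black holes rotate and move, and either effect turns the problem into a quasilinear equation of mixed type on an unbounded domain. It has been solved for one fluid. When the speeds of sound and light coincide the equation is linear, and Petrich, Shapiro, and Teukolsky~\cite{PST} found an explicit solution. For other fluids there are formal expansions, notably those of Beskin and Pidoprygora~\cite{BP} and Pariev~\cite{Pariev}, and many simulations, for example~\cite{FIP,ATSL}. To our knowledge, no existence theorem is available for a rotating or moving hole once sound is slower than light. Existence is not a formality here, as smooth transonic flows need not survive perturbation~\cite{Morawetz}. The closest rigorous results concern nozzles and annuli~\cite{Kuzmin,WX,WXY}.

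Our purpose is to prove such a theorem. The guiding idea comes from the work of Ramadan and Walsh~\cite{RW} on compressible water waves. They take a large, nondegenerate incompressible solution and use the compressibility as a continuation parameter. We do the same with the solution of~\cite{PST}, which is why neither the spin nor the wind has to be small.

\subsection{Governing equations}

We normalize the speed of light and the mass of the hole to $1$, and neglect the gravity of the fluid. For a spin $|a|\le1$, put
\[
\Sigma=r^2+a^2\cos^2\theta,\qquad \Delta=r^2-2r+a^2,\qquad r_\pm=1\pm\sqrt{1-a^2}.
\]
In ingoing coordinates, which are regular at the horizon $r=r_+$, the Kerr metric $g$ has volume form $\Sigma\,dt\,dr\,d\omega$ and inverse
\begin{equation}\label{metric}
\Sigma g^{-1}=-(\Sigma+2r)\partial_t^2+4r\,\partial_t\partial_r+\Delta\partial_r^2+2a\,\partial_r\partial_\varphi+g_{S^2}^{-1}.
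\end{equation}
Here $\omega=(\theta,\varphi)\in S^2$. We write $x=r\omega$ and $\partial$ for the Euclidean gradient in $x$. The symbols $\nabla$, $\divS$, and $\Delta_S$ refer to the unit sphere.

The fluid is barotropic, with four-velocity $U$, particle density $n$, and specific enthalpy $h$. We normalize $n=h=1$ at infinity. The sound speed is given by $c^2=d\log h/d\log n$. Set
\[
f=\frac nh,\qquad \mu=\frac{d\log f}{d\log h}=\frac1{c^2}-1 .
\]
We call $\mu$ the \emph{compressibility}. For irrotational flow, $hU$ is the spacetime gradient of a potential $\Phi$, and the Euler equations reduce to the conservation of the current $nU$; see~\cite{Moncrief}. Equivalently,
\[
\Box_g\Phi=-\mu\,g^{-1}(d\Phi,d\log h),\qquad h^2=-g^{-1}(d\Phi,d\Phi).
\]
For the \emph{stiff} fluid $\mu=0$, so the potential is harmonic, as it is in incompressible flow.

Let $V\in\mathbb R^3$ with $|V|<1$ be the velocity of the wind, and let $\Gamma=(1-|V|^2)^{-1/2}$. A steady flow has $\Phi=-\Gamma t+\psi(x)$, where
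\begin{gather}
\partial_r\big(f(h)(\Delta\psi_r-2r\Gamma+a\psi_\varphi)\big)+\divS\big(f(h)(\nabla\psi+a\psi_r\partial_\varphi)\big)=0,\label{steady}\\
\Sigma h^2=(\Sigma+2r)\Gamma^2+4r\Gamma\psi_r-\Delta\psi_r^2-2a\psi_r\psi_\varphi-|\nabla\psi|^2.\label{bernoulli}
\end{gather}
Fix once and for all an integer $N\ge3$. An \emph{accretion flow} is a $C^N$ solution of \eqref{steady}--\eqref{bernoulli} on $\{r\ge r_1\}$, for some $r_1<r_+$, such that $h>0$ and $\partial\psi\to\Gamma V$ as $r\to\infty$. No boundary condition is imposed at $r=r_1$. The \emph{accretion rate}
\begin{equation}\label{rate}
\mathfrak m=\int_{S^2}f(h)\,(2r\Gamma-\Delta\psi_r-a\psi_\varphi)\,d\omega
\end{equation}
is independent of $r$, and is to be found as part of the solution.

The principal symbol of \eqref{steady} is a positive multiple of the spatial part of $g^{-1}-\mu U\otimes U$. At infinity it is positive definite exactly when $|V|<c$. On the horizon $dr$ is null and $U^r<0$, so for $\mu>0$ the equation is hyperbolic there. An accretion flow with $\mu>0$ and a subsonic wind is therefore necessarily \emph{transonic}.

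\subsection{Statement of results}

Our first theorem places no smallness restriction on the spin, the speed of the wind, or its direction.

\begin{theorem}[Lightly compressible accretion]\label{light theorem}
Let $\mu=\lambda\nu(h)$, with $\nu$ smooth and positive on $(0,\infty)$. For every $|a|<1$ and $|V|<1$ there exists $\lambda_0>0$ such that a transonic accretion flow $\psi^\lambda$ exists for $0<\lambda<\lambda_0$. The threshold $\lambda_0$ can be taken uniform on compact sets of $(a,V)$.

For fixed $(a,V)$, there is an asymptotic expansion $\psi^\lambda\sim\sum_{j\ge0}\lambda^j\psi_j$, valid to all orders in $C^N$ on compact sets. Its leading term is the solution \eqref{PST} of~\cite{PST}. If $h_0$ is the enthalpy of that solution and $L(h)=\int_1^h\nu(s)\,ds/s$, then
\begin{equation}\label{rate expansion}
\mathfrak m=8\pi r_+\Gamma+\lambda\int_{r=r_+}L(h_0)\,(2r_+\Gamma-a\partial_\varphi\psi_0)\,d\omega+O(\lambda^2).
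\end{equation}
\end{theorem}

The method also applies far from the stiff fluid. Recall that a \emph{polytrope} with index $\gamma>1$ and asymptotic sound speed $\sqrt\varepsilon$ is defined by
\begin{equation}\label{polytrope}
h=1+\varepsilon\,\frac{n^{\gamma-1}-1}{\gamma-1},\qquad 0<\varepsilon<\gamma-1 .
\end{equation}

\begin{theorem}[Slowly rotating and moving holes]\label{slow theorem}
Suppose that $c(h)$ is smooth near $[1,\infty)$ with $0<c<1$. Suppose also that $h^2-1-3c(h)^2$ has exactly one zero in $(1,\infty)$, and that it is simple. Then a transonic accretion flow exists whenever $|a|+|V|$ is sufficiently small. This includes every fluid with constant sound speed and every polytrope with $1<\gamma\le2$.
\end{theorem}

Interstellar gas has $\varepsilon\ll1$. In this regime we can again allow any spin.

\begin{theorem}[Cold gas]\label{cold theorem}
Let $1<\gamma<5/3$. There exists $\varepsilon_0>0$ such that, for every $0<\varepsilon<\varepsilon_0$ and every $|a|\le1$, the polytrope \eqref{polytrope} admits an axisymmetric transonic accretion flow with $V=0$.
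\end{theorem}

\begin{remark}
The construction in~\cite{RW} uses the analytic implicit function theorem and is confined to subsonic flow. That tool is not available here, because inverting the linearized operator recovers only one of the two derivatives in the nonlinearity. We replace it by Theorem~\ref{continuation theorem}. As a consequence, our expansion is only asymptotic, and the smallness thresholds may depend on $N$.
\end{remark}

\begin{remark}
The flows in Theorems~\ref{light theorem} and~\ref{slow theorem} are locally unique, in the sense made precise in Theorem~\ref{continuation theorem}. We do not treat rapid spin at intermediate sound speeds, supersonic winds, or dynamical stability.
\end{remark}

\subsection{Plan of the article}

Section~\ref{prelim section} fixes notation and recalls the spherical flows. Section~\ref{continuation section} proves the continuation theorem. It rests on a multiplier that is coercive at once in the elliptic region, in the ergoregion, and across the sonic surface. Multipliers for equations of mixed type go back to Friedrichs~\cite{Friedrichs}. The positivity at the sonic surface is the red-shift effect~\cite{DR,Vasy}, which is also the mechanism behind the estimates for accelerating flows in~\cite{Kuzmin}. The passage from coercivity to existence follows Kato~\cite{Kato}.

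Theorem~\ref{light theorem} is proved in Section~\ref{light section}. Theorems~\ref{slow theorem} and~\ref{cold theorem} are proved in Section~\ref{other section}. In a cold gas the sonic radius is of order $1/\varepsilon$, so the last result needs a further estimate, uniform over a very long supersonic region.

\section{Preliminaries}\label{prelim section}

\subsection{Notation}

Let $\rho=1/r$ and $D=r\partial_r$, and let $\Omega_1,\Omega_2,\Omega_3$ be the rotation fields. We write $Z$ for any of these four vector fields, and $Z^I$, $\Omega^K$ for words in them. On $\{r\ge r_1\}$ define
\[
\langle u,\tilde u\rangle=\int_{r_1}^\infty\!\!\int_{S^2}u\tilde u\,r^{-1/2}\,d\omega\,dr,\qquad \|u\|_k^2=\sum_{|I|\le k}\langle Z^Iu,Z^Iu\rangle ,
\]
and let $\Hs^k$ be the corresponding space, with $\Hs^\infty=\bigcap_k\Hs^k$. Thus $u\in\Hs^k$ means that $r^{1/4}u$ lies in $H^k$ of the half-cylinder with axial coordinate $\log r$. In particular, $|Z^Iu|\le Cr^{-1/4}\|u\|_k$ for $|I|\le k-2$.

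We also use norms that include the inner boundary:
\[
[u]^2=\|u\|_1^2+\int_{r=r_1}\big(u^2+(Du)^2+|\nabla u|^2\big)\,d\omega,\qquad \tn u^2=\sum_{|I|\le k}[Z^Iu]^2 .
\]
Finally, $\Lambda=(-\Delta_S)^{1/2}$. Since $\sum_i\Omega_i^2=\Delta_S$ commutes with rotations,
\begin{equation}\label{casimir}
\sum_{|K|=l}\langle\Omega^Ku,\Omega^K\tilde u\rangle=\langle\Lambda^lu,\Lambda^l\tilde u\rangle .
\end{equation}

\subsection{Hyperbolic equations}\label{hyperbolic section}

We use two standard facts about equations on $S^2$ with smooth coefficients~\cite[Chapter 16]{Taylor}.

\begin{enumerate}[label=\rm(\roman*)]
\item A symmetrizable quasilinear first-order system has a unique local solution for data in $H^s$, $s\ge3$. The solution persists while its $H^s$ norm is bounded and its values stay in a compact subset of the region where the system is symmetrizable.
\item Consider a quasilinear wave equation that is strictly hyperbolic at the zero solution on a compact time interval. If the data are small in $H^s\times H^{s-1}$, $s\ge4$, and the source is small in $C^s$, then a unique solution exists on the whole interval. Its size is bounded by a constant times that of the data and the source.
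\end{enumerate}

\subsection{Spherically symmetric flows}

The following lemma contains both the Bondi and the Michel solutions.

\begin{lemma}[Spherical flows]\label{spherical lemma}
Let $n(b)$ be smooth and positive near $[0,\bar b)$, where $\bar b\le\infty$, with $n(0)=1$. Assume that $G=n^2/b^3$ tends to $\infty$ as $b\to\bar b$, and that it has a single critical point in $(0,\bar b)$, which is nondegenerate. Then there are smooth positive functions $b(r)$, $w(r)$ on $(0,\infty)$ with
\[
w^2=2/r-2b,\qquad r^2n(b)\,w=\mathrm{const}.
\]
They are smooth functions of $\rho$ at $\rho=0$, where they vanish, and $rb\to0$ as $r\to0$. The function $1-w^2n'/n$ has exactly one zero $r_0$. This zero is simple, and $r_0b(r_0)=3/4$.
\end{lemma}

\begin{proof}
With $\zeta=rb$, we have $(r^2nw)^2=2G(b)\zeta^3(1-\zeta)$. The function $\zeta^3(1-\zeta)$ on $(0,1)$ and the function $1/G$ on $(0,\bar b)$ both vanish at the endpoints, and each has a single critical point, a nondegenerate maximum. Choose the constant so that the maxima correspond. By the Morse lemma, there is a diffeomorphism $\zeta(b)$ from $(0,\bar b)$ onto $(0,1)$, with $\zeta'<0$, along which $G\zeta^3(1-\zeta)$ is constant. Then $r=\zeta/b$ has $dr/db<0$ and ranges over $(0,\infty)$.

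Smoothness at $\rho=0$ follows from the implicit function theorem applied to $b=\rho-w^2/2$ and $w=\mathrm{const}\cdot\rho^2/n(b)$. Differentiating the two relations gives
\[
1-w^2n'/n=(3-4\zeta)\,r^{-2}\,dr/db,
\]
which proves the last assertions.
\end{proof}

\section{Continuation of transonic flows}\label{continuation section}

We consider equations on $\{r\ge r_2\}$, $r_2>0$, of the form
\begin{equation}\label{abstract}
\N_p(\psi):=r^2\operatorname{div}_xF(p,\rho,\omega,\partial\psi)=0,
\end{equation}
where the parameter $p$ ranges over a neighborhood of $p_*\in\mathbb R^d$. A smooth function $\xi_\infty(p)\in\mathbb R^3$ prescribes the limit of $\partial\psi$ at infinity. We assume the following.

\begin{enumerate}[label=\rm(H\arabic*)]
\item\label{H1} There is a solution $\psi_*$ for $p=p_*$ whose gradient is a smooth function of $(\rho,\omega)\in[0,1/r_2]\times S^2$ and equals $\xi_\infty(p_*)$ at $\rho=0$. The map $F$ is smooth near the graph of this gradient, and is independent of $\omega$ when $\rho=0$.
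\item\label{H2} The linearization of $\N_{p_*}$ at $\psi_*$ is
\[
P=\partial_r(\alpha\,\partial_r)+2a\,\partial_r\partial_\varphi+\beta\Delta_S .
\]
Here $A:=\alpha/r^2$ and $\beta>0$ are smooth functions of $\rho$ that equal $1$ at $\rho=0$. The function $\alpha$ has exactly one zero $r_0$, which is simple and exceeds $r_2$. Moreover, one of the following holds:
\[
\text{(K)}\quad \alpha=\Delta,\ \ \beta=1,\ \ |a|<1,\ \ r_2>1;\qquad\qquad \text{(S)}\quad a=0 .
\]
\end{enumerate}

\begin{theorem}[Continuation]\label{continuation theorem}
Assume \ref{H1} and \ref{H2}, and let $k=N+2$. There exist $r_1\in(r_2,r_0)$ and $\eta_0,C>0$ with the following properties. For $|p-p_*|$ sufficiently small, \eqref{abstract} has a solution $\psi=\psi_p+u$ on $\{r\ge r_1\}$ with
\[
\|u\|_{k+1}\le C|p-p_*|,
\]
where $\psi_p$ is the function in Lemma~\ref{far field lemma}. It is the only solution of this form with $\|u\|_{k+1}\le\eta_0$. In case {\rm(S)}, the solution extends uniquely to $\{r\ge r_2\}$, and $\|u\|_{C^N(r_2\le r\le r_0)}\le C|p-p_*|$.
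\end{theorem}

\subsection{Abstract operator equation}

We first remove the part of the solution that does not decay.

\begin{lemma}[Far field]\label{far field lemma}
There is a family
\[
\psi_p=\psi_*+(\xi_\infty(p)-\xi_\infty(p_*))\cdot x+\ell_p\log r+y_p(\omega),
\]
smooth in $p$ and with $\psi_{p_*}=\psi_*$, such that $E_p:=\N_p(\psi_p)$ is $\rho$ times a smooth function of $(p,\rho,\omega)$.
\end{lemma}

\begin{proof}
For any choice of $(\ell,y)$, the flux $F(p,\rho,\omega,\partial\psi_p)$ is smooth in $(\rho,\omega)$ and constant at $\rho=0$. Hence $\N_p(\psi_p)$ is smooth in $(\rho,\omega)$, and its value at $\rho=0$ is
\[
r^2M_p^{ij}\partial_i\partial_j(\ell\log r+y)+S_p(\omega).
\]
Here $M_p$ is the symmetric part of the constant matrix $\partial_\xi F(p,0,\omega,\xi_\infty(p))$, and $S_p$ is smooth in $(p,\omega)$ with $S_{p_*}=0$. By \ref{H2}, $M_{p_*}$ is the identity.

A linear change of variables turns $M_p^{ij}\partial_i\partial_j$ into the Laplacian, and it preserves the class of functions $\ell\log r+y(\omega)$. For the Laplacian, $r^2$ times the operator acts by $(\ell,y)\mapsto\ell+\Delta_Sy$, which is invertible if $y$ is taken modulo constants. We can therefore make the displayed expression vanish, with $y_p$ of mean zero and $(\ell_p,y_p)$ smooth in $p$.
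\end{proof}

Since $E_{p_*}=0$, we have $\|E_p\|_j\le C_j|p-p_*|$ for all $j$. Each $r\partial_i$ is a combination of the fields $Z$ with coefficients smooth on $S^2$. It follows that
\begin{equation}\label{operator}
\F_p(u):=\N_p(\psi_p+u)=E_p+Pu+\mathscr R_p(u),\qquad \mathscr R_p(u)=B^{ij}Z_iZ_ju+B^iZ_iu .
\end{equation}
The coefficients $B$ are smooth functions of $(p,\rho,\omega,\partial u)$ that vanish when $p=p_*$ and $\partial u=0$. We may take $B^{ij}$ symmetric, because the span of the fields $Z$ is closed under commutators.

\subsection{Linear a priori estimates}

For a constant $\kappa>0$, define
\[
\chi=r^{1/2}-r_0^{1/2},\qquad m(r)=\kappa\int_r^\infty\frac{\chi}{\alpha}\,dr',\qquad X=D-r^{1/2}m .
\]
The quotient $\chi/\alpha$ is smooth and positive. Thus $m$ is comparable to $\kappa r^{-1/2}$, and $r^{1/2}m$ is bounded together with all its $D$-derivatives.

\begin{lemma}[Coercivity]\label{base lemma}
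There exist $\kappa>0$, $r_1\in(r_2,r_0)$, and $c_0>0$ such that
\begin{equation}\label{base}
\langle Pu,Xu\rangle+j\langle(DA)Du,Du\rangle\ge c_0[u]^2\qquad\text{for all }u\in\Hs^2\text{ and }0\le j\le k .
\end{equation}
In case {\rm(K)}, these constants are independent of $k$.
\end{lemma}

\begin{proof}
By density, we may assume that $u$ vanishes for large $r$. We have $r^{-1/2}Xu=r^{1/2}u_r-mu$ and $\alpha m'=-\kappa\chi$. After integration by parts, the left side of \eqref{base} becomes
\begin{align*}
&\iint\Big(\mathcal Au_r^2+\mathcal B|\nabla u|^2+2am\,u_ru_\varphi+\tfrac\kappa4r^{-1/2}u^2\Big)\,d\omega\,dr\\
&\qquad+\int_{r=r_1}\Big(\tfrac12r^{1/2}\big(|\alpha|u_r^2+\beta|\nabla u|^2\big)+\alpha m\,uu_r+\tfrac\kappa2\chi u^2\Big)\,d\omega,
\end{align*}
where
\[
\mathcal A=\tfrac12r^{1/2}\Big(\alpha'-\frac\alpha{2r}\Big)+\alpha m+jr^{3/2}DA,\qquad \mathcal B=\tfrac12(r^{1/2}\beta)'+\beta m .
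\]
We claim that $\kappa$ can be chosen so that, for $r\ge r_0$, the first integrand is at least
\begin{equation}\label{bulk}
c_1\big(r^{3/2}u_r^2+r^{-1/2}|\nabla u|^2+r^{-1/2}u^2\big)
\end{equation}
with some $c_1>0$.

In case (K) we have $r_0=r_+>1$ and $DA=2\rho-2a^2\rho^2>0$ for $r>1$. Since $\Delta\le r(r-1)$, we get $\mathcal A\ge\frac34r^{1/2}(r-1)$ for $r\ge r_0$, and also $\mathcal B\ge\frac14r^{-1/2}$. The cross term is bounded by $C\kappa(r^{3/2}u_r^2+r^{-1/2}|\nabla u|^2)$. The claim holds for small $\kappa$.

In case (S) there is no cross term. Because $\alpha(r_0)=0<\alpha'(r_0)$, both $\alpha'-\alpha/(2r)$ and $DA$ are positive on an interval $[r_0,r_3]$ that does not depend on $\kappa$. For $r\ge r_3$, the term $\alpha m$ is comparable to $\kappa r^{3/2}$, while the rest of $\mathcal A$ is $O(r^{3/2})$ and independent of $\kappa$. In the same way, $\beta m$ dominates $\mathcal B$ on $r\ge r_0$. The claim holds for large $\kappa$.

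Now fix $\kappa$. By continuity, \eqref{bulk} remains a lower bound on $r\ge r_1$, with $c_1/2$ in place of $c_1$, if $r_1$ is close to $r_0$. The boundary integrand is at least
\[
\tfrac14r^{1/2}|\alpha|u_r^2+\tfrac12r^{1/2}\beta|\nabla u|^2-\big(r^{-1/2}|\alpha|m^2+\tfrac\kappa2|\chi|\big)u^2 .
\]
The coefficient of $u^2$ tends to $0$ as $r_1\to r_0$. The trace inequality $\int_{r=r_1}u^2\le C\|u\|_1^2$ holds uniformly for such $r_1$, so this term can be absorbed. Fixing $r_1$ gives \eqref{base}. In case (K) the term containing $j$ is nonnegative, so only $j=0$ is needed to choose the constants.
\end{proof}

For $\delta>0$, introduce the equivalent inner product on $\Hs^k$
\[
(u,\tilde u)=\sum_{j+l\le k}\delta^j\langle D^j\Lambda^lu,D^j\Lambda^l\tilde u\rangle .
\]

\begin{lemma}[Higher-order coercivity]\label{high lemma}
For $\delta$ sufficiently small, there exists $c_2>0$ such that $(Pu,Xu)\ge c_2\tn u^2$ for all $u\in\Hs^{k+2}$.
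\end{lemma}

\begin{proof}
Put $e_{j,l}=[D^j\Lambda^lu]$, and let $S_j^2$ be the sum of the $e_{i,l}^2$ over $i<j$ and $i+l\le k$. Fix $j+l\le k$, and set $v=\Lambda^lu$ and $v_j=D^jv$. The operators $P$ and $X$ commute with $\Lambda$, and
\[
P=AD^2+(\rho\alpha'-A)D+2a\rho\,D\partial_\varphi+\beta\Delta_S .
\]
Therefore
\[
D^jPv=Pv_j+j(DA)Dv_j+R_1,\qquad D^jXv=Xv_j+R_2 .
\]
If $j=0$, the remainders vanish. Otherwise $R_1$ is a combination, with bounded coefficients, of $D^iv$ and $D^i\partial_\varphi v$ for $i\le j$, and of $D^i\Delta_Sv$ for $i<j$. The term $R_2$ is a combination of $D^iv$ for $i<j$. Hence
\[
\|R_1\|_0+[R_2]+\|v_j\|_0\le CS_j .
\]
One integration by parts gives $|\langle Pv_j,R_2\rangle|\le C[v_j][R_2]$. Applying \eqref{base} to $v_j$, we find that
\[
\langle D^jPv,D^jXv\rangle\ge c_0e_{j,l}^2-Ce_{j,l}S_j-CS_j^2\ge\tfrac12c_0e_{j,l}^2-CS_j^2 .
\]
Multiply by $\delta^j$ and sum. The negative terms total at most $C\delta\sum\delta^je_{j,l}^2$, so they are absorbed for small $\delta$. By \eqref{casimir}, what remains is equivalent to $\tn u^2$.
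\end{proof}

\subsection{Nonlinear estimates}

\begin{lemma}[Nonlinear terms]\label{nonlinear lemma}
Suppose that $|p-p_*|+\|u\|_{k+1}+\|\tilde u\|_{k+1}\le\eta$, with $\eta$ sufficiently small.
\begin{enumerate}[label=\rm(\alph*)]
\item If $u\in\Hs^{k+2}$, then $|(\mathscr R_p(u),Xu)|\le C\eta\tn u^2$.
\item We have $[u-\tilde u]\le C\|\F_p(u)-\F_p(\tilde u)\|_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients $B$ and their first $Z$-derivatives are $O(\eta)$ pointwise. The field $D$ commutes with every $Z$, and $B^{ij}$ is symmetric, so
\[
B^{ij}Z_jv\,Z_iDv=\tfrac12B^{ij}D(Z_iv\,Z_jv).
\]
Integrating by parts, we obtain for $v\in\Hs^2$
\begin{equation}\label{parts}
|\langle B^{ij}Z_iZ_jv,Dv\rangle|\le C\eta[v]^2,\qquad |\langle B^{ij}Z_iZ_jv,\tilde v\rangle|\le C\eta[v][\tilde v].
\end{equation}

For (a), use \eqref{casimir} to write the inner product in terms of the operators $T=D^j\Omega^K$ of order at most $k$. Each $B$ is the sum of its value at $\partial u=0$, which is $O(\eta)$ with all its $Z$-derivatives, and a function that is $O(\eta)$ in $H^k$ of the cylinder. Since $H^{k-1}$ is an algebra,
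\[
\|T\mathscr R_p(u)-B^{ij}Z_iZ_jTu\|_0\le C\eta\|u\|_{k+1}.
\]
Also $[TXu-DTu]\le C\tn u$. Part (a) now follows from \eqref{parts} with $v=Tu$.

For (b), let $v=u-\tilde u$. Then $\F_p(u)-\F_p(\tilde u)$ equals $Pv+B^{ij}Z_iZ_jv$ plus first-order terms in $v$ whose coefficients are $O(\eta)$ pointwise. Pair with $Xv$ and use \eqref{base} and \eqref{parts}.
\end{proof}

\subsection{Proof of the continuation theorem}

\begin{proof}[Proof of Theorem~\ref{continuation theorem}]
We use a Galerkin scheme adapted to $X$. Let $g_1,g_2,\dots$ be products of a function in $C_c^\infty(r_1,\infty)$ and a spherical harmonic. Choose them so that a continuous function orthogonal to all of them vanishes. Define $G_i\in\Hs^k$ by
\[
(v,G_i)=\langle v,g_i\rangle\qquad\text{for all }v\in\Hs^k .
\]
Then $G_i$ is a radial function times the same harmonic. The radial factor solves an ordinary differential equation of order $2k$, with constant coefficients in the variable $\log r$ and a compactly supported right side. It is thus smooth up to $r=r_1$, and for large $r$ it is a finite sum of terms $r^s(\log r)^l$. Membership in $\Hs^k$ forces $\operatorname{Re}s<-1/4$, so $G_i\in\Hs^\infty$. Because $m>0$, the function
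\[
v_i(r,\omega)=-\int_r^\infty\exp\Big(-\int_r^{r'}s^{-1/2}m(s)\,ds\Big)G_i(r',\omega)\,\frac{dr'}{r'}
\]
also lies in $\Hs^\infty$. It satisfies $Xv_i=G_i$.

Let $\mathscr V_l$ be the span of $v_1,\dots,v_l$, and let $p\neq p_*$. By Lemmas~\ref{high lemma} and~\ref{nonlinear lemma}, every $u\in\mathscr V_l$ with $|p-p_*|+\|u\|_{k+1}$ small satisfies
\[
(\F_p(u),Xu)\ge\tfrac12c_2\tn u^2-C|p-p_*|\,\|u\|_{k+1}.
\]
The right side is positive on the sphere $\|u\|_{k+1}=C'|p-p_*|$, for a constant $C'$ independent of $l$. By Brouwer's theorem, the enclosed ball contains some $u_l\in\mathscr V_l$ with $(\F_p(u_l),Xv)=0$ for all $v\in\mathscr V_l$. Taking $v=v_i$ gives
\[
\langle\F_p(u_l),g_i\rangle=0\qquad\text{for }i\le l .
\]
A subsequence converges weakly in $\Hs^{k+1}$, and in $C^2$ on compact sets. Its limit $u$ solves $\F_p(u)=0$ and obeys the stated bound. Uniqueness follows from Lemma~\ref{nonlinear lemma}(b).

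In case (S), fix $r'\in(r_1,r_0)$. On $[r_2,r']$ we have $\alpha<0<\beta$. There \eqref{operator} is a quasilinear wave equation on $S^2$, with $-r$ as time. Its source and its Cauchy data in $H^k\times H^{k-1}$ at $r'$ are $O(|p-p_*|)$. Fact (ii) of Section~\ref{hyperbolic section} provides the extension and the estimate. By uniqueness, the extension agrees with $u$ on $[r_1,r']$.
\end{proof}

\section{Lightly compressible accretion flows}\label{light section}

Equation \eqref{steady} has the form \eqref{abstract}. Indeed, $F$ is $(\Sigma/r^2)f(h)$ times the spatial part of $g^{-1}d\Phi$ in the coordinates $(t,x)$. By \eqref{metric}, the components of $g^{-1}$ in these coordinates are smooth functions of $(a,\rho,\omega)$, and they reduce to the Minkowski metric at $\rho=0$. So $F$ is smooth wherever $h>0$ and the equation of state is smooth, and it is independent of $\omega$ at $\rho=0$. We take $\xi_\infty=\Gamma V$.

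\subsection{The incompressible solution}

When $\lambda=0$ we have $f=1$, and \eqref{steady} reads $P\psi=2\Gamma$ with $P$ as in case (K). Put $e=V\cdot\omega$. Since $\Delta_Se=-2e$, a solution is
\begin{equation}\label{PST}
\psi_0=\Gamma\big(2\log(r-r_-)+(r-1)e+ae_\varphi\big).
\end{equation}
This is the flow of~\cite{PST} in our coordinates. To continue it, we need to know that its four-velocity is timelike everywhere outside the hole.

\begin{lemma}[Positivity of the enthalpy]\label{timelike lemma}
For all $|a|<1$ and $|V|<1$, the enthalpy $h_0$ of \eqref{PST} is positive on $\{r\ge r_+\}$ and tends to $1$ at infinity.
\end{lemma}

\begin{proof}
Let $s=2/(r-r_-)$, and let $V_\perp$ be the part of $V$ orthogonal to the axis. We have $\psi_{0,r}=\Gamma(s+e)$ and $\Delta s=2(r-r_+)$. Moreover,
\[
\Gamma^{-2}|\nabla\psi_0|^2=(r-1)^2|V|^2+a^2|V_\perp|^2-\big((r-1)e+ae_\varphi\big)^2,\qquad e_\varphi^2+e_{\varphi\varphi}^2=|V_\perp|^2\sin^2\theta ,
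\]
and $e+e_{\varphi\varphi}=V_3\cos\theta$. Substituting into \eqref{bernoulli} gives
\begin{align*}
\Gamma^{-2}\Sigma h_0^2={}&\big(r^2+2r-(r-1)^2|V|^2\big)+(1-|V|^2)a^2\cos^2\theta+(e^2+4r_+e)\\
&+2s\big(r+r_+-a(r-1)e_\varphi-a^2e_{\varphi\varphi}\big).
\end{align*}
The first bracket is at least $4r-1$. As $|e|<1<r_+$, we have $e^2+4r_+e\ge1-4r_+$. The last bracket is at least $r_+$. Hence
\[
\Gamma^{-2}\Sigma h_0^2\ge4(r-r_+)+2sr_+>0 .
\]
The limit at infinity can be read off from the same formula.
\end{proof}

\subsection{Existence and the Janzen--Rayleigh expansion}

\begin{proof}[Proof of Theorem~\ref{light theorem}]
Take $p=(a,V,\lambda)$ and $f=e^{\lambda L(h)}$. Let $p_*=(a_*,V_*,0)$, and let $\psi_*$ be the corresponding function \eqref{PST}. By Lemma~\ref{timelike lemma}, $h_0>0$ on $\{r\ge r_2\}$ for some $r_2\in(1,r_+(a_*))$. So \ref{H1} and \ref{H2} hold, in case (K). Theorem~\ref{continuation theorem} gives a solution on $\{r\ge r_1\}$ for all $p$ near $p_*$. For such $p$ we have $r_1<r_+(a)$, $h>0$, and $|V|<c$ at infinity. The solution is therefore a transonic accretion flow when $\lambda>0$. A finite covering gives uniformity on compact sets.

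Now fix $(a,V)$ and regard $\lambda$ as the only parameter. The Galerkin argument applied to $P$ alone works for every $k$ with the same $r_1$, and solutions are unique by \eqref{base}. Hence $P$ is a bijection of $\Hs^\infty$. Expanding \eqref{operator} in $\lambda$ and inverting $P$ at each order, we obtain $u_1,u_2,\ldots\in\Hs^\infty$ such that
\[
\|\F_\lambda(u^{(l)})\|_0=O(\lambda^{l+1}),\qquad u^{(l)}=\sum_{j=1}^l\lambda^ju_j .
\]
Lemma~\ref{nonlinear lemma}(b) gives $\|u-u^{(l)}\|_1=O(\lambda^{l+1})$. Interpolating with the bound in $\Hs^{k+1}$ gives $\|u-u^{(l)}\|_k=O(\lambda^{(l+1)/k})$. As $l$ is arbitrary, the expansion holds to all orders in $\Hs^k$, and so in $C^N$. The far-field term of Lemma~\ref{far field lemma} is smooth in $\lambda$, so $\psi^\lambda$ has an expansion as well.

Finally, evaluate \eqref{rate} at $r=r_+$, where $\Delta=0$. Using $f=1+\lambda L(h_0)+O(\lambda^2)$ and $\int\psi_\varphi\,d\omega=0$, we arrive at \eqref{rate expansion}.
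\end{proof}

\begin{remark}
For $a=0$, $V=0$, and $\nu=1$, we have $h_0=2$ on the horizon. Then \eqref{rate expansion} reads $\mathfrak m=16\pi(1+\lambda\log2)+O(\lambda^2)$. This agrees with the exact Michel rate $\pi c^{-3}(1+3c^2)^{(1+3c^2)/(2c^2)}$ for $c^{-2}=1+\lambda$.
\end{remark}

\section{Accretion far from the stiff fluid}\label{other section}

\subsection{Slowly rotating and moving holes}

\begin{proof}[Proof of Theorem~\ref{slow theorem}]
Put $b=\frac12(1-h^{-2})$, so that $\bar b=\frac12$ and $n'/n=h^2/c^2$. Then
\[
\frac{d\log G}{db}=\frac{2h^2}{c^2(h^2-1)}\,(h^2-1-3c^2).
\]
Also $n\ge h$ for $h\ge1$, so $G\to\infty$ as $b\to\frac12$. Lemma~\ref{spherical lemma} applies and gives $h(r)$ and $w(r)$ with $h^2(1-2\rho+w^2)=1$. Define $\psi_*(r)$ by
\[
\psi_*'=\frac{h^2-1-2\rho}{2\rho+hw}=\frac{2\rho-hw}{1-2\rho}.
\]
The first expression is smooth for $r>0$, and the second is smooth at $\rho=0$. One checks that \eqref{bernoulli} holds with $a=0$ and $\Gamma=1$, and that $U^r=-w$. So $\psi_*$ solves \eqref{steady}; it is the Michel flow.

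The linearization at $\psi_*$ has $\beta=f$ and
\[
\alpha=r^2f\,(1-2\rho-\mu w^2)=r^2fh^{-2}\,(1-w^2n'/n).
\]
By Lemma~\ref{spherical lemma}, $\alpha$ has a single zero $r_0>3/2$, and it is simple. We are in case (S) with $r_2=1$ and $p=(a,V)$. Theorem~\ref{continuation theorem} gives the flow.

If $c$ is constant, the hypothesis on $h^2-1-3c^2$ is clear. For a polytrope, $c^2=(\gamma-1)(1-\bar h/h)$ with $\bar h=1-\varepsilon/(\gamma-1)\in(0,1)$. Then $h^2-1-3c^2$ is strictly convex, negative at $h=1$, and positive for large $h$. It thus has exactly one zero in $(1,\infty)$, and the zero is simple.
\end{proof}

\subsection{Cold gas: the sonic region}

Let $q=\gamma-1\in(0,\frac23)$ and $V=0$. We look for $\psi=\psi(r,\theta)$. In terms of $y=\nabla\psi$ and $J=2r-\Delta\psi_r$, equations \eqref{steady} and \eqref{bernoulli} give
\begin{equation}\label{axisymmetric}
\partial_r(fJ)=\divS(fy),\qquad J^2=2r(r^2+a^2)-\Delta\big(\Sigma(h^2-1)+|y|^2\big).
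\end{equation}
Far from the hole, set
\[
R=\varepsilon r,\qquad \psi=\int\frac{2r}{\Delta}\,dr+\varepsilon^{-1/2}\Psi(R,\omega).
\]
Write $\Delta_\varepsilon=\varepsilon^2\Delta$ and $\Sigma_\varepsilon=\varepsilon^2\Sigma$. The equations become
\begin{equation}\label{outer}
\begin{gathered}
\partial_R(f\Delta_\varepsilon\Psi_R)+\divS(f\nabla\Psi)=0,\qquad h^2=1+2\varepsilon b,\\
2\Sigma_\varepsilon b=\frac{2R(R^2+\varepsilon^2a^2)}{\Delta_\varepsilon}-\Delta_\varepsilon\Psi_R^2-|\nabla\Psi|^2 .
\end{gathered}
\end{equation}
By \eqref{polytrope}, $n^q=1+q(\sqrt{1+2\varepsilon b}-1)/\varepsilon$. Hence \eqref{outer} has the form \eqref{abstract} in the variable $R$, with $\xi_\infty=0$, and it depends smoothly on $p=(\varepsilon,\varepsilon a)$ near $p_*=0$.

At $p=0$ we have $f=n=(1+qb)^{1/q}$ and $b=1/R-\frac12|\partial\Psi|^2$, which is Bondi's problem. Since $q<\frac23$, the function $G$ tends to infinity as $b\to\infty$. Its only critical point is $b=3/(2-3q)$, and this point is nondegenerate. Lemma~\ref{spherical lemma} gives a solution with $\Psi_*'=-w$. Its linearization has $\alpha=R^2n(1-w^2n'/n)$ and $\beta=n$, so we are in case (S).

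Fix $s=N+2$, and apply Theorem~\ref{continuation theorem} with $s+1$ in place of $N$. For any small $R_1>0$, and all small $\varepsilon$, we obtain a solution of \eqref{outer} on $\{R\ge R_1/2\}$ with
\begin{equation}\label{outer bound}
\|\Psi-\Psi_*\|_{C^{s+1}(R_1/2\le R\le R_1)}\le C(R_1)\,\varepsilon,
\end{equation}
uniformly in $|a|\le1$. The problem is invariant under rotations about the axis and under $\varphi\mapsto-\varphi$. By uniqueness, $\Psi=\Psi(R,\theta)$. It remains to continue this solution inward from $r=R_1/\varepsilon$ past the horizon.

\subsection{Cold gas: the supersonic region}

We use the sound speed as an unknown, as in~\cite{MUK}, so that the equations do not degenerate as the pressure becomes negligible. Let
\[
\tau=\log\frac{R_1}R,\qquad \sigma=\frac\Sigma{r^2},\qquad d=\frac\Delta{r^2},\qquad Y=r^{-1/2}y,\qquad z=(Rn^q)^{1/2},\qquad \bu=(Y,z).
\]
Put also $W=\frac12r(h^2-1)$ and $v=r^{-3/2}J$. Then
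\begin{gather*}
h=1+\frac{\rho(z^2-R)}q,\qquad c^2=\frac{\rho z^2}h,\qquad W=\frac{(z^2-R)(h+1)}{2q},\\
v^2=2(1+a^2\rho^2)-d\,(2\sigma W+|Y|^2).
\end{gather*}
These quantities, and the positive root $v$, are smooth functions of $(\rho,R,\omega,\bu)$ when $0\le\rho\le2$ and $R+|\bu|$ is small. The angular gradient of \eqref{bernoulli} is
\begin{equation}\label{angular}
J\,y_r=\tfrac12\nabla\big(|y|^2+\Sigma(h^2-1)\big).
\end{equation}
Together with \eqref{axisymmetric}, this gives
\begin{equation}\label{inner}
v\,(Y_\tau-\tfrac12Y)+\nabla_YY+\nabla(\sigma W)=0,\qquad \partial_\tau(fv)+\divS(fY)=\tfrac32fv .
\end{equation}

\begin{lemma}[Symmetric form]\label{symmetric lemma}
For $\rho\le2$ and $R+|\bu|$ small, \eqref{inner} can be written as
\begin{equation}\label{system}
\bu_\tau+\mathcal M^i\nabla_i\bu=\big(\tfrac12Y-v^{-1}W\nabla\sigma,\ -\varpi z+zQ\big),\qquad \varpi=\frac{5-3\gamma}4 .
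\end{equation}
The matrices $\mathcal M^i$ are smooth in $(\rho,R,\omega,\bu)$, vanish at $\bu=0$, and have a smooth, block diagonal, uniformly positive symmetrizer $\mathcal M_0$. The scalar $Q$ is a smooth function of $(\rho,R,\sigma,|Y|^2,Y\cdot\nabla\sigma,z)$ that is $O(\rho+R+|\bu|)$.
\end{lemma}

\begin{proof}
At fixed $r$ we have $dW=hz^2\,d\log n$, $d\log f=(1-c^2)\,d\log n$, and $d\log n=2\,dz/(qz)$. The first equation in \eqref{inner} is therefore
\begin{equation}\label{Y equation}
Y_\tau+v^{-1}\nabla_YY+\frac{2\sigma hz}{qv}\nabla z=\tfrac12Y-v^{-1}W\nabla\sigma .
\end{equation}
Put $\vartheta=\sigma hz^2/(1-c^2)$, so that $\sigma W_\tau=-\sigma W+\vartheta(\log f)_\tau$. Differentiating the formula for $v^2$ gives
\[
vv_\tau=-d\,(\sigma W_\tau+Y\cdot Y_\tau)+\tfrac12\rho\,\partial_\rho v^2,
\]
where $\partial_\rho$ is taken with $W$ and $Y$ fixed. Insert this into the second equation of \eqref{inner}, and eliminate $Y_\tau$ by the first. With $\iota=d\vartheta/v^2$ and $S=I+(d/v^2)\,Y\otimes Y$, the result is
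\[
(1-\iota)(\log f)_\tau+\frac{1+\iota}v\,Y\cdot\nabla\log f+\frac1v\,S:\nabla Y=\tfrac32-Q_0,
\]
where
\[
Q_0=v^{-2}\Big(d\,\sigma W-\tfrac12d\,|Y|^2+\frac dv\,W\,Y\cdot\nabla\sigma+\tfrac12\rho\,\partial_\rho v^2\Big).
\]
Since $(\log f)_\tau=2(1-c^2)(z_\tau+z/2)/(qz)$, this is
\begin{equation}\label{z equation}
z_\tau+\frac{1+\iota}{(1-\iota)v}\,Y\cdot\nabla z+\frac{qz\,S:\nabla Y}{2(1-c^2)(1-\iota)v}=-\frac z2+\frac{qz\,(\frac32-Q_0)}{2(1-c^2)(1-\iota)} .
\end{equation}
The right side has the stated form, because $\frac12-\frac34q=\varpi$. Finally, multiply \eqref{Y equation} by $S$ and \eqref{z equation} by $4\sigma h(1-c^2)(1-\iota)/q^2$. Both off-diagonal blocks then carry the factor $2\sigma hzS/(qv)$, so the system is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cold theorem}]
We solve \eqref{system} with the data provided by $\Psi$ at $\tau=0$, and show that the solution persists until $\rho=2$. Let $\mathcal L^K$ denote Lie derivatives along the rotation fields, and set
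\[
\mathcal E^2=\sum_{1\le|K|\le s}\int_{S^2}\mathcal M_0\,\mathcal L^K\bu\cdot\mathcal L^K\bu\,d\omega .
\]
No nonzero vector field on $S^2$ is rotation invariant. Hence $\mathcal E$ is equivalent to $\|Y\|_{H^s}+\|\nabla z\|_{H^{s-1}}$, and $\|\bu\|_{H^s}\le C(\mathcal E+\max|z|)$.

Suppose that $R+\|\bu\|_{H^s}\le\eta$ on some interval of $\tau$. Unless indicated otherwise, the constants below depend only on $\gamma$ and $s$. Note that $\int\rho\,d\tau\le2$, since $\rho_\tau=\rho$.

Equation \eqref{z equation} is a transport equation for $z$ with source $z\,(-\varpi+O(\rho+\eta))$. For small $\eta$ it gives
\begin{equation}\label{z bound}
0<z\le Ce^{-\varpi\tau/2}\max z|_{\tau=0}.
\end{equation}

Next, apply $\mathcal L^K$ to \eqref{system} and pair with $\mathcal M_0\mathcal L^K\bu$. The terms that arise are estimated as follows.
\begin{itemize}
\item The linear term $(\frac12Y,-\varpi z)$ contributes at most $\frac12\mathcal E^2$, since $\mathcal M_0$ is block diagonal.
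\item The quantities $\partial_\tau\mathcal M_0$ and $\nabla_i(\mathcal M_0\mathcal M^i)$ are $O(\rho+\eta)$ pointwise.
\item The commutators with $\mathcal M^i\nabla_i$ are $O(\eta\mathcal E)$ in $L^2$, since $\mathcal M^i$ vanishes at $\bu=0$.
\item The remaining terms depend explicitly on $\omega$ only through $\sigma$, whose angular derivatives are $O(\rho^2)$. Their Lie derivatives are therefore bounded in $L^2$ by $C(\rho+\eta)\mathcal E+C\rho^2(R+\max z)$.
\end{itemize}
Fix $\eta$ small. Using \eqref{z bound} and $R=R_1e^{-\tau}$, we obtain
\[
\frac{d\mathcal E}{d\tau}\le\big(\tfrac34+C\rho\big)\mathcal E+C\rho^2e^{-\varpi\tau/2}.
\]
By \eqref{outer bound}, $\mathcal E(0)\le C(R_1)\varepsilon$. Moreover $e^\tau=R_1\rho/\varepsilon$. Gr\"onwall's inequality now yields
\begin{equation}\label{E bound}
\mathcal E(\tau)\le Ce^{3\tau/4}\mathcal E(0)+C\rho^2e^{-\varpi\tau/2}\le C(R_1)\big(\varepsilon^{1/4}+\varepsilon^{\varpi/2}\big).
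\end{equation}

At $\tau=0$ we have $z^2=R_1+qR_1b(R_1)+O(\varepsilon)$, where $b$ belongs to the Bondi flow. By Lemma~\ref{spherical lemma}, $R_1b(R_1)\to0$ as $R_1\to0$. Choose first $R_1$ and then $\varepsilon$ small. Estimates \eqref{z bound} and \eqref{E bound} then give $R+\|\bu\|_{H^s}\le\eta/2$. By continuity and fact (i) of Section~\ref{hyperbolic section}, the solution exists down to $r=\frac12<r_+$. By uniqueness, it agrees with the outer solution on $R_1/2\le R\le R_1$ and inherits its symmetries. In particular, $y$ is an axisymmetric multiple of $\partial_\theta$. So $\nabla_yy=\frac12\nabla|y|^2$, and \eqref{angular} holds.

It remains to recover the potential. Continue $\psi$ inward by
\[
\psi_r=\frac{\Sigma(h^2-1)+|y|^2-2r}{2r+J}.
\]
The formula for $J^2$ in \eqref{axisymmetric} shows that $J=2r-\Delta\psi_r$. It follows that \eqref{bernoulli} holds with $y$ in place of $\nabla\psi$. Comparing its angular gradient with \eqref{angular} gives $\nabla\psi_r=y_r$, and hence $\nabla\psi=y$. Thus $\psi$ is a $C^N$ solution of \eqref{steady}--\eqref{bernoulli} on $\{r\ge\frac12\}$, with $h>0$ and $\partial\psi\to0$ at infinity. It is transonic because $\mu>0$ and $V=0$.
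\end{proof}

\end{document}
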